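# Exact Euclidean minimum spanning trees in three dimensions in near-linear time for bounded-precision inputs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute an exact Euclidean minimum spanning tree, and an exact bichromatic closest pair, of $n$ points in $\mathbb R^3$ in deterministic time $n\log^{O(1)}\Phi$, where $\Phi$ is the spread. For polynomially bounded integer coordinates this is $n\log^{O(1)}n$. The best previous exponent, even for such inputs, was $4/3$, and dates from 1991. The main tool is a new sparsity theorem for almost-closest red–blue pairs. We also show that the same running time in $\mathbb R^4$ would give a near-linear algorithm for Hopcroft's problem with polynomially bounded integer data.

## 1. Introduction

Can the Euclidean minimum spanning tree (EMST) of $n$ points in $\mathbb R^d$ be computed in time close to $n\log n$? This is Problem 5 in the list of Mitchell and O'Rourke [MO]. The planar case is classical, and the first open case is $d=3$. The problem is essentially equivalent to finding a bichromatic closest pair (BCP), that is, a closest red–blue pair in a two-coloured point set.

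The *spread* $\Phi$ of a set of distinct points is the ratio of its largest to its smallest pairwise distance. As in earlier work, time is measured on the real RAM.

### Previous results in three dimensions

- Agarwal, Edelsbrunner, Schwarzkopf and Welzl [AESW] solved EMST and BCP in expected time $O((n\log n)^{4/3})$.
- Chan and Zheng [CZ, Corollary 6.4] improved this to expected time $O(n^{4/3})$. To my knowledge this is the best previous bound, even for polynomially bounded integer coordinates.
- Erickson [E2] showed that the Delaunay triangulation, which contains the EMST, has size $O(\Phi^3)$. This is below $n^{4/3}$ only for $\Phi<n^{4/9}$.
- Edelsbrunner and Sharir [ES] proved that there are $O(n^{4/3})$ bichromatic closest pairs.

The running time $n^{4/3}$ has been believed to be essentially optimal [E1]. Gan and Tao [GT] base their hardness result for three-dimensional DBSCAN clustering on that belief.

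### New results

Throughout, $C$ denotes a sufficiently large absolute constant.

**Theorem 1.** An exact EMST and an exact BCP of $n$ points in $\mathbb R^3$ with spread $\Phi$ can be computed deterministically in time $O(n\log^C 2\Phi)$.

For $b$-bit integer coordinates the time is $O(nb^C)$. This answers the three-dimensional question for inputs with polylogarithmically many bits per coordinate. The improvement over $n^{4/3}$ remains polynomial for spreads up to $2^{n^{c}}$, for some constant $c>0$. The exponent $C$ is large and has not been optimized. I do not obtain a bound independent of the spread for arbitrary real inputs.

The running time rests on the following theorem.

**Theorem 2.** Fix $K\ge1$, and let $0<\alpha,\beta\le 1/2$. Take $n$ red and blue points in $\mathbb R^3$ with all red–blue distances at least $1$. Let $G$ be a graph of red–blue pairs such that:

- every edge $xy$ satisfies $|x-y|^2\le 1+K\alpha^2\beta^2$;
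- the neighbours of each blue point are pairwise at least $\alpha$ apart;
- the neighbours of each red point are pairwise at least $\beta$ apart.

Then $G$ has $O_K\big(n\log^C\frac1{\alpha\beta}\big)$ edges.

Scaling the BCP distance to $1$ and taking $\alpha=\beta=1/(2\Phi)$ gives an improvement of [ES] in the same range of spreads.

**Corollary 3.** There are $O(n\log^C2\Phi)$ bichromatic closest pairs among $n$ points in $\mathbb R^3$.

Section 4 gives the reduction from Hopcroft's problem to the four-dimensional case.

### The approach

The algorithm resembles the scheme that Held and de Lorenzo [HL] use for weighted Voronoi diagrams. They grow circles around the sites, keep only the active parts, and compute collisions only between sites in a common *candidate set*. Their candidate sets, taken from Har-Peled and Raichel [HR], are small because the weights are random.

A BCP is the first red–blue collision among growing spheres. Here there are no random weights to exploit. Instead, we approach the collision time in geometrically shrinking steps, and after each step we rebuild the candidate sets from the pairs that are still active. Theorem 2 keeps their total size near-linear.

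Besides textbook algorithms, we use one published result.

**Dynamic extreme points** (Chan [C]). A set of $m$ points in $\mathbb R^3$ can be preprocessed deterministically in $O(m\log m)$ time so that deletions take $O(\log^4m)$ amortized time, and a point minimizing a query linear function is found in $O(\log^2m)$ time.

Degeneracies in this structure are handled by standard symbolic perturbation.

## 2. Proof of Theorem 2

We pass to a subgraph in which the inner product of the two displacements along any three-edge path is almost determined. Such a subgraph contains no five-edge walk that almost closes up. A counting argument then shows that it is sparse.

Red points are written $x,x',\dots$ and blue points $y,y',\dots$. We write $N(\cdot)$ for neighbourhoods and $|G|$ for the number of edges. Put $L=\log_2\frac1{\alpha\beta}$ and $\sigma(x,y)=|x-y|^2-1\ge0$. Expanding squares gives
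$$\sigma(x,y)+\sigma(x',y')-\sigma(x',y)-\sigma(x,y')=-2(x'-x)\cdot(y'-y).\tag{1}$$

Let $\theta>0$ be a small absolute constant. Constants in $O(\cdot)$ do not depend on $\theta$ unless we write $O_\theta(\cdot)$.

We use the following *thinning* step. If every ball of radius $R$ contains at most $m$ points of a set, then greedy colouring splits the set into $m$ classes, each with pairwise distances greater than $R$. Applying this to all neighbourhoods on one side of a graph colours its edges.

**Normalization.** Colour each edge $xy$ by the cell containing $y-x$ in a grid whose cells have diameter $\theta$. Also thin the neighbourhoods of blue points to separation $\sqrt K\alpha$. This uses $O_{\theta,K}(1)$ colours, so it suffices to treat one colour class.

Rename $\sqrt K\alpha$ as $\alpha$, which does not increase $L$. If $\alpha>\theta$ or $\beta>\theta$, then all degrees on one side are at most one and we are done. So we may assume that

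- $\alpha,\beta\le\theta$, and every neighbourhood has diameter at most $\theta$;
- $0\le\sigma\le\varepsilon:=\alpha^2\beta^2$ on every edge.

### 2.1 Three-edge paths

Fix an edge $xy$ and put $\nu=y-x$. For $x'\in N(y)\setminus\{x\}$ and $y'\in N(x)\setminus\{y\}$, put $\xi=x'-x$ and $\eta=y'-y$. Comparing $\sigma(x',y)$ and $\sigma(x,y')$ with $\sigma(x,y)$ gives
$$\big|\xi\cdot\nu-\tfrac12|\xi|^2\big|\le\varepsilon,\qquad \big|\eta\cdot\nu+\tfrac12|\eta|^2\big|\le\varepsilon.\tag{2}$$
Take $e_3=\nu/|\nu|$ as the third coordinate direction. Since $\varepsilon\le\theta^2\min(|\xi|^2,|\eta|^2)$,
$$\xi_3=(\tfrac12+O(\theta))|\xi|^2,\qquad \eta_3=-(\tfrac12+O(\theta))|\eta|^2.\tag{3}$$

Let a bar denote projection onto $\nu^\perp$. By (3), projection changes the directions of $\xi$ and $\eta$ by $O(\theta)$ and preserves at least half of their lengths. By (1), $\xi\cdot\eta\le\varepsilon\le|\xi|^2|\eta|^2$. Hence
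$$\bar\xi\cdot\bar\eta\le2|\xi|^2|\eta|^2.\tag{4}$$

Let $a(xy)$ be the least $r$ for which there are $x^+,x^-\in N(y)\setminus\{x\}$, both within distance $r$ of $x$, with $\angle x^+xx^-\ge5\pi/6$. Put $a(xy)=\infty$ if there are no such points. Define $b(xy)$ symmetrically, using $y^\pm\in N(x)\setminus\{y\}$.

**Lemma 4.** If $a(xy)\le\theta|\xi|$ and $b(xy)\le\theta|\eta|$, then
$$\xi\cdot\eta=-(\tfrac14+O(\theta))|\xi|^2|\eta|^2.\tag{5}$$

*Proof.* Write $a=a(xy)$, $b=b(xy)$, $\xi^\pm=x^\pm-x$ and $\eta^\pm=y^\pm-y$. In the plane $\nu^\perp$, the angle between $\bar\xi^+$ and $\bar\xi^-$ is at least $3\pi/4$, and so is the angle between $\bar\eta^+$ and $\bar\eta^-$. By (4), each $\bar\xi^\pm$ makes an angle of at least $\pi/2-O(ab)$ with each $\bar\eta^\pm$.

The two kinds of direction must alternate around the circle. Otherwise the four arcs between them would have total length at least $5\pi/2-O(\theta^2)>2\pi$. Each arc therefore has length at least $\pi/2-O(ab)$. As the lengths sum to $2\pi$, each is $\pi/2+O(ab)$.

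So $\nu^\perp$ has an orthonormal basis $e_1,e_2$ such that the direction of $\bar\xi^\pm$ is within $O(ab)$ of $\pm e_1$, and that of $\bar\eta^\pm$ is within $O(ab)$ of $\pm e_2$.

By (4), $\bar\xi\cdot\bar\eta^\pm/|\bar\eta^\pm|\le4|\xi|^2b$. Using both signs,
$$|\xi_2|\le4|\xi|^2b+O(|\xi|ab)=O(\theta|\xi|^2|\eta|).$$
Symmetrically, $|\eta_1|=O(\theta|\xi||\eta|^2)$. Thus $\xi_1\eta_1+\xi_2\eta_2=O(\theta|\xi|^2|\eta|^2)$, and (3) gives (5). ∎

**Lemma 5.** There is a subgraph $G'$ with $|G|\le O(n)+O_\theta(L^2)|G'|$ in which every path $x'\,y\,x\,y'$ satisfies (5) and $\varepsilon\le\theta^2|\xi|^2|\eta|^2$.

*Proof.* We use a classical fact of Erdős–Szekeres type: there is an absolute constant $m_0$ such that any $m_0$ points in $\mathbb R^3$ determine an angle of at least $5\pi/6$. To see this, partition the sphere into finitely many pieces of angular diameter at most $\pi/6$. Colour each pair $i<j$ by the piece containing the direction of $p_j-p_i$. Ramsey's theorem gives a monochromatic triple $i<j<k$, and its angle at $p_j$ is at least $5\pi/6$.

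So fewer than $m_0$ edges at each blue point have $a=\infty$, and fewer than $m_0$ at each red point have $b=\infty$. Discard these $O(n)$ edges.

Label every remaining edge by the power of two $r$ with $r/2<a(xy)\le r$. There are $O(L)$ labels. Fix $y$ and $r$, and consider the points $x$ for which $xy$ has label $r$. A set of diameter $r/2$ contains fewer than $m_0$ of them, since otherwise one would have $a(xy)\le r/2$. We can therefore thin these points to separation $r/\theta$ with $O_\theta(1)$ colours.

Do the same for $b$. Let $G'$ be the largest of the resulting $O_\theta(L^2)$ classes. Every path $x'\,y\,x\,y'$ in $G'$ has $\alpha\le a(xy)\le\theta|\xi|$ and $\beta\le b(xy)\le\theta|\eta|$, where $a$ and $b$ are still measured in $G$. This gives the bound on $\varepsilon$, and Lemma 4 gives (5). ∎

### 2.2 A forbidden walk

Call a walk $x''\,y'\,x\,y\,x'\,y''$ *almost closed* if $x'\ne x$, $y'\ne y$, and
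$$|x''-x'|\le3\theta|x'-x|,\qquad |y''-y'|\le3\theta|y'-y|.$$

**Lemma 6.** If $\theta$ is small enough, then $G'$ has no almost closed walk.

*Proof.* Suppose it has one. Keep the notation $\nu,\xi,\eta$, and put
$$A=|\xi|,\quad B=|\eta|,\quad u=x''-x',\quad v=y''-y'.$$
Then $A,B\le\theta$, $|u|\le3\theta A$ and $|v|\le3\theta B$. In particular $x''\ne x$ and $y''\ne y$.

Apply (5) to the paths $x'yxy'$, $x''y'xy$ and $xyx'y''$. It shows that $\xi\cdot\eta$, $(\xi+u)\cdot\eta$ and $\xi\cdot(\eta+v)$ are all $O(A^2B^2)$. Hence
$$\xi\cdot\eta,\quad u\cdot\eta,\quad \xi\cdot v\quad\text{are all }O(A^2B^2).\tag{6}$$

We claim that $u\cdot v=O(\theta A^2B^2)$. Use orthonormal coordinates with $e_3=\nu/|\nu|$ and $e_1=\bar\xi/|\bar\xi|$. Then $\xi_2=0$ and $\xi_1\ge A/2$. From (3) and (6) we get $\eta_1=O(AB^2)$, and hence $|\eta_2|\ge B/2$.

Apply (2) at the edge $xy'$, whose vector is $\nu+\eta$:
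$$(\xi+u)\cdot(\nu+\eta)=\tfrac12|\xi+u|^2+O(\varepsilon).$$
Subtracting $\xi\cdot\nu=\frac12A^2+O(\varepsilon)$ and using (6) gives $u_3=O(\theta A^2)$. Likewise, (2) at the edge $x'y$ reads
$$(\eta+v)\cdot(\nu-\xi)=-\tfrac12|\eta+v|^2+O(\varepsilon),$$
and gives $v_3=O(\theta B^2)$.

By (6) again,
$$u_2\eta_2=u\cdot\eta-u_1\eta_1-u_3\eta_3=O(A^2B^2),\qquad \xi_1v_1=\xi\cdot v-\xi_3v_3=O(A^2B^2).$$
Altogether,
$$u=\big(O(\theta A),\,O(A^2B),\,O(\theta A^2)\big),\qquad v=\big(O(AB^2),\,O(\theta B),\,O(\theta B^2)\big).$$
This proves the claim.

Now use (1) twice. First, by (5),
$$\sigma(x',y')\ge-2\xi\cdot\eta-\varepsilon\ge(\tfrac12-O(\theta))A^2B^2.$$
Second, since $x''y'$ and $x'y''$ are edges,
$$\sigma(x',y')+\sigma(x'',y'')\le2\varepsilon-2u\cdot v=O(\theta A^2B^2).$$
For small $\theta$ these force $\sigma(x'',y'')<0$. This is impossible, because all red–blue distances are at least $1$. ∎

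Fix such a $\theta$. From now on all constants may depend on it.

### 2.3 Graphs without the forbidden walk are sparse

Call a finite set $T$ *binary* if it is a single point, or if it is the disjoint union of two binary sets $T_1,T_2$ with
$$\max(\operatorname{diam}T_1,\operatorname{diam}T_2)\le\theta\operatorname{dist}(T_1,T_2).\tag{7}$$
A binary set comes with a binary tree whose nodes are subsets of it. By induction, nonempty subsets of binary sets are binary.

The next lemma is in the spirit of metric Ramsey theory [BLMN].

**Lemma 7.** There is a constant $c>0$ such that every set $S$ of $D\ge1$ points in $\mathbb R^3$ has a binary subset of size at least $D^c$.

*Proof.* Let $\lambda=\theta/3$. Choose $\kappa$ so that a unit ball can be partitioned into $\kappa$ sets of diameter at most $\lambda^2$. Put $\gamma=1/(8\kappa)$, and define $c\in(0,1)$ by $\gamma^c=2/3$.

We use induction on $D$, and may assume $D\ge2$. Among closed balls that are centred at a point of $S$ and contain at least $\gamma D$ points of $S$, take one of least radius. Let $o$ be its centre.

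Put $R_k=\lambda^k\max_{p\in S}|p-o|$, and let $t_k$ count the points of $S$ farther than $R_k$ from $o$. Then $t_0=0$ and $t_1\ge1$. Let $k\ge1$ be least with $t_{k+1}\le2t_k$. It exists because the sequence is bounded, and it satisfies $t_{k-1}\le t_k/2$.

The shell $R_k<|p-o|\le R_{k-1}$ therefore contains at least $t_k/2\ge t_{k+1}/4$ points of $S$. Among them is a nonempty set $S_2$ with diameter at most $R_{k+1}$ and size at least $t_{k+1}/(4\kappa)$. Let $S_1$ consist of the points of $S$ within distance $R_{k+1}$ of $o$. Since $2\lambda\le\theta(1-\lambda)$, the sets $S_1,S_2$ satisfy (7). Also,
$$|S_2|\ge2\gamma(D-|S_1|).$$

We have $|S_1|\ge\gamma D$. Otherwise the chosen ball would have radius greater than $R_{k+1}$, while $|S_2|\ge\gamma D$. A ball of radius $R_{k+1}$ around a point of $S_2$ would then contradict minimality.

Put $z=|S_1|/D\in[\gamma,1]$. By concavity of $z\mapsto z^c$,
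$$1-z^c\le\frac{1-\gamma^c}{1-\gamma}(1-z)\le\tfrac23(1-z)\le(\gamma(1-z))^c.$$
Hence $|S_1|^c+|S_2|^c\ge D^c$. Apply the induction hypothesis to $S_1$ and $S_2$, and take the union. ∎

Let $T$ be binary of size $M\ge2$, and let $x\in T$. For each internal node $s$ containing $x$, let $s_x$ be its child containing $x$, and put
$$w_x(s)=\log_M(|s|/|s_x|).$$
These weights telescope to $1$, so $w_x$ is a probability distribution on the proper ancestors of $x$.

Say that $Z\subseteq T$ *splits* a node if it meets both children. Call $x\in Z$ *poor for $Z$* if the ancestors of $x$ split by $Z$ have total $w_x$-weight at most $1/2$.

**Lemma 8.** At most $\sqrt M$ points are poor for any given $Z$.

*Proof.* This is Kraft's inequality. For $Z\ne\emptyset$, descend randomly from the root. At a split node, choose a child with probability proportional to its size. At any other node, take the unique child meeting $Z$. The descent ends at $x\in Z$ with probability $M^{-W}$, where $W$ is the weight of the split ancestors of $x$. For a poor point this probability is at least $M^{-1/2}$. ∎

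**Completing the proof of Theorem 2.** Around each vertex $z$, partition the region $\{p:\alpha\beta\le|p-z|\le1\}$ into $m=O(L)$ *sectors*, so that $|p-p'|\le\theta|p-z|$ whenever $p,p'$ lie in the same sector. A constant number of sectors per dyadic shell suffices.

Put $M=16m^2$, and suppose that $|G'|>2nM^{1/c}$. We will find an almost closed walk. All neighbourhoods now refer to $G'$.

By repeated use of Lemma 7, partition each neighbourhood into binary *blocks* of size exactly $M$ and fewer than $M^{1/c}$ leftover points. For a block $T\subseteq N(y)$ and a sector $J$ around $y$, put
$$Z(T,J)=\{x\in T: x\text{ has a neighbour in }J\}.$$
Call an edge $xy$ with $x\in T$ *bad at $y$* if $x$ is poor for some $Z(T,J)$ containing it. By Lemma 8, each block yields at most $m\sqrt M=M/4$ such edges. So at most $|G'|/4$ edges are bad at their blue end. Make the symmetric definitions at red vertices, with the same bound.

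At most $nM^{1/c}<|G'|/2$ edges are left over at one of their ends. Hence some edge $xy$ is neither bad nor left over at either end. Let $T\subseteq N(y)$ be the block containing $x$, and let $T'\subseteq N(x)$ be the block containing $y$.

For each proper ancestor $s$ of $x$ in the tree of $T$, choose a point $p_s\in s\setminus s_x$. Let $I_s$ be the sector around $x$ containing $p_s$. Since $p_s$ is adjacent to $y$, we have $y\in Z(T',I_s)$.

Symmetrically, for each proper ancestor $t$ of $y$ in the tree of $T'$, choose $q_t\in t\setminus t_y$. Let $J_t$ be the sector around $y$ containing $q_t$. Then $x\in Z(T,J_t)$.

Draw $s$ from $w_x$ and $t$ from $w_y$ independently. Because $xy$ is not bad at either end:

- for each fixed $t$, the set $Z(T,J_t)$ splits $s$ with probability greater than $1/2$;
- for each fixed $s$, the set $Z(T',I_s)$ splits $t$ with probability greater than $1/2$.

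So both events occur for some pair $(s,t)$. The first gives a point $x'\in s\setminus s_x$ with a neighbour $y''\in J_t$. The second gives a point $y'\in t\setminus t_y$ with a neighbour $x''\in I_s$.

By (7), $|p_s-x'|\le\theta|x'-x|$. By the definition of sectors,
$$|x''-p_s|\le\theta|p_s-x|\le2\theta|x'-x|.$$
Thus $|x''-x'|\le3\theta|x'-x|$, and symmetrically $|y''-y'|\le3\theta|y'-y|$. The walk $x''\,y'\,x\,y\,x'\,y''$ is almost closed, contradicting Lemma 6.

Therefore $|G'|=O(nL^{2/c})$, and Lemma 5 gives $|G|=O(nL^{2+2/c})$. ∎

## 3. Proof of Theorem 1

We first solve a separated instance of BCP.

**Proposition 9.** Let the red set $P$ and the blue set $Q$ lie in two axis-parallel unit cubes whose distance is between $2$ and $12$. Suppose that the $n$ points are pairwise at least $2^{1-L}$ apart, for a given integer $L\ge2$. Then a BCP can be found in time $nL^{O(1)}$.

Subdivide both cubes dyadically into half-open cells. A cell of *level* $i$ has side $2^{-i}$. Write $I_i(x)$ and $J_j(y)$ for the cells of levels $i$ and $j$ containing $x\in P$ and $y\in Q$. A cell of level at least $L$ contains at most one point, so $\log n=O(L)$. All cells used have level $O(L)$, so locating points in them and dictionary operations on them take time $L^{O(1)}$.

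For the analysis, fix a closest pair $(x^*,y^*)$. Let $\delta\in[2,16]$ be its distance, and put $\tau^*=\delta^2$.

### 3.1 Candidates and a collision test

A *candidate* is a tuple $(I,J,X,Y)$, where $I,J$ are cells and $X\subseteq P\cap I$, $Y\subseteq Q\cap J$ are nonempty. Its *shape* is the pair of levels of $I$ and $J$.

A *$k$-family* is a collection of candidates such that:

- every shape $(i,j)$ has $i+j=k$;
- no two candidates have the same pair $(I,J)$;
- some candidate has $(x^*,y^*)\in X\times Y$.

Its *size* is $\sum(|X|+|Y|)$. Splitting each $J$ into its eight children, and dropping empty parts, *refines* a $k$-family into a $(k+1)$-family of at most eight times the size.

In each candidate fix points $x_0\in X$ and $y_0\in Y$. For $\tau\ge0$, call $(x,y)\in X\times Y$ *$\tau$-close* in this candidate if
$$|x-y|^2\le\tau+\frac{|x-x_0|^2\,|y-y_0|^2}{\tau+|x_0-y_0|^2}.\tag{8}$$
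In a $k$-family, the fraction is at most $\varepsilon_k:=3\cdot4^{-k}$. Thus
$$|x-y|^2\le\tau\ \Longrightarrow\ (x,y)\text{ is $\tau$-close}\ \Longrightarrow\ |x-y|^2\le\tau+\varepsilon_k.\tag{9}$$

An exact distance test is a halfspace query in four dimensions. The extra term in (8) removes one dimension.

**Lemma 10.** Fix a candidate and $\tau$. Any $X'\subseteq X$ can be preprocessed in time $|X'|L^{O(1)}$ to support the following operations in amortized time $L^{O(1)}$:

- delete a point from $X'$;
- given $y\in Y$, find a point of $X'$ that is $\tau$-close to $y$, or report that there is none.

The same holds with the colours exchanged.

*Proof.* Translate so that $y_0=0$, and put $D=\tau+|x_0|^2$. Since $D-|x-x_0|^2=2x\cdot x_0-(|x|^2-\tau)$, condition (8) is equivalent to
$$(|x|^2-\tau)\Big(1-\frac{|y|^2}{D}\Big)-2x\cdot\Big(y-\frac{|y|^2}{D}x_0\Big)\le0.$$
We have $x\cdot x_0\ge|x_0|(|x_0|-\sqrt3)>0$. So for fixed $y$, this is a linear inequality in
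$$F(x)=\frac{(x,\ |x|^2-\tau)}{x\cdot x_0}\in\mathbb R^4.$$
All the points $F(x)$ lie in the three-dimensional affine space $\{(p,h):p\cdot x_0=1\}$. Use Chan's structure in that space. Finally, (8) is symmetric in the two colours. ∎

### 3.2 One phase

We maintain a number $\tau\le\tau^*$, initially $0$. Refining the trivial $0$-family twice gives a $2$-family. We then run phases $k=2,\dots,2L-1$. Phase $k$ turns a $k$-family into a $(k+1)$-family in three steps.

**Step 1: advance the wavefront.** While no candidate contains a $(\tau+\varepsilon_k)$-close pair, increase $\tau$ by $\varepsilon_k$. Each test uses Lemma 10.

Some candidate contains $(x^*,y^*)$, so by (9) each increase preserves $\tau\le\tau^*$. When the loop stops, (9) gives $\tau^*\le\tau+2\varepsilon_k$. There are $O(1)$ iterations, because the previous phase left $\tau^*-\tau\le8\varepsilon_k$. In the first phase we use $\tau^*\le256$ instead.

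Call a pair *active* in a candidate if it is $(\tau+2\varepsilon_k)$-close there. The pair $(x^*,y^*)$ is active in some candidate, and every active pair satisfies
$$|x-y|^2\le\tau^*+3\varepsilon_k.\tag{10}$$

**Step 2: select a sparse set of active pairs.** For each source shape $(i',j')$ and each target shape $(i,j)$, with $i'+j'=i+j=k$, we build a graph $G$ of active pairs with two properties.

1. Each blue point has at most one neighbour in each cell of level $i$. Each red point has at most one neighbour in each cell of level $j$.
2. If $(x,y)$ is active in a candidate of shape $(i',j')$, then $x$ has a neighbour in $J_j(y)$, or $y$ has a neighbour in $I_i(x)$.

By symmetry between the colours, assume $i'\le i$ and $j'\ge j$. Start with $G$ empty, and process the candidates $(I,J,X,Y)$ of the source shape one at a time, as follows.

> Let $\hat J$ be the level-$j$ cell containing $J$. Let $X'$ be the set of points of $X$ that have no neighbour in $\hat J$ so far. Take the points $y\in Y$ in turn. In every level-$i$ cell containing a point of $X'$ that is active with $y$, choose one such point $x$, add $xy$ to $G$, and delete $x$ from $X'$.

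Property 1 holds for red points by the definition of $X'$. For a blue point $y$, the source candidates containing $y$ all have the same $J$, so their cells $I$ are distinct. Since $i'\le i$, a level-$i$ cell meets at most one of these cells. Thus property 1 holds for $y$ too.

For property 2, consider the moment when we start to process $y$ in the given candidate. If $x\notin X'$, then $x$ already has a neighbour in $\hat J=J_j(y)$. If $x\in X'$, then $y$ receives a neighbour in $I_i(x)$.

To implement the step, build a balanced binary tree whose leaves are the level-$i$ cells meeting $X'$. At each node, store the structure of Lemma 10 for the points below it. For each $y$, descend into exactly those nodes that contain a point active with $y$. If $y$ receives $h$ edges, this takes $O(1+h\log n)$ queries and deletions. So $G$ is built in time $(\text{family size}+|G|)L^{O(1)}$.

To bound $|G|$, split its edges $xy$ into $64$ classes by the parities of the grid coordinates of $I_i(x)$ and $J_j(y)$. Scale by $1/\delta$. By property 1, each class satisfies the separation conditions of Theorem 2 with
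$$\alpha=2^{-i}/\delta,\qquad\beta=2^{-j}/\delta.$$
By (10), its squared edge lengths are at most
$$1+3\varepsilon_k/\delta^2=1+9\delta^2\alpha^2\beta^2\le1+2304\,\alpha^2\beta^2.$$
Theorem 2 gives $|G|\le nL^{O(1)}$.

**Step 3: rebuild the candidates.** Let $H$ be the union of the $(k+1)^2$ graphs from Step 2, together with one arbitrary red–blue edge at each point. For each pair of cells $I,J$ whose levels sum to $k-1$ and which are joined by an edge of $H$, create a candidate. Its sets $X$ and $Y$ consist of the endpoints of the edges of $H$ between $I$ and $J$. The total size is at most $2k|H|\le nL^{O(1)}$.

We check that this is a $(k-1)$-family. Let $j\in\{0,\dots,k-1\}$ be largest such that $x^*$ has an $H$-neighbour in $J_j(y^*)$. The arbitrary edges ensure that $j$ exists. Put $i=k-1-j$. Then $y^*$ has an $H$-neighbour in $I_i(x^*)$:

- If $i=0$, its arbitrary edge provides one.
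- If $i>0$, then $x^*$ has no neighbour in $J_{j+1}(y^*)$. Apply property 2 with target shape $(i,j+1)$, taking as source the shape of a candidate in which $(x^*,y^*)$ is active.

So the candidate for $(I_i(x^*),J_j(y^*))$ contains both $x^*$ and $y^*$. Refine twice to obtain a $(k+1)$-family.

**Proof of Proposition 9.** The size bound in Step 3 comes directly from Theorem 2 and does not depend on the size of the previous family. Hence all families have size $nL^{O(1)}$ with one fixed exponent, and the $O(L)$ phases take total time $nL^{O(1)}$.

We end with a $2L$-family. Each of its candidates has a cell of level at least $L$, so $|X|=1$ or $|Y|=1$. We can therefore examine all remaining pairs in time linear in the family size. They include $(x^*,y^*)$, so the shortest is an exact BCP. ∎

### 3.3 From separated pairs to the spanning tree

This reduction is standard [AESW, CK]. We include it to track the spread.

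Compute the smallest interpoint distance $d_{\min}$ by the classical $O(n\log n)$ algorithm. Take a bounding cube whose side is at least the diameter of the input and at most a constant times it. Subdivide it dyadically until the cell side is below $d_{\min}/12$. This gives $O(\log2\Phi)$ grids.

In each grid, of side $s$ say, consider every two nonempty cells whose distance is in $[2s,12s]$. Rescale by $1/s$ and find a closest pair between them by Proposition 9, with $L=O(\log2\Phi)$. Let $E$ be the set of pairs found. Each point takes part in $O(1)$ calls per grid, and $n=O(\Phi^3)$ by packing. So $|E|=O(n\log2\Phi)$, and the total time is $O(n\log^C2\Phi)$.

We claim that any two input points $p,q$ are joined in $E$ by a path whose edges have length at most $|p-q|$. Use induction on the rank of $|p-q|$ among the pairwise distances.

Choose the grid with $6s\le|p-q|<12s$. The cells of $p$ and $q$ are at distance between $(6-2\sqrt3)s>2s$ and $12s$. So $E$ contains a pair $p'q'$ between these cells with $|p'-q'|\le|p-q|$. Both $|p-p'|$ and $|q-q'|$ are at most $\sqrt3s<|p-q|$. The induction hypothesis connects $p$ to $p'$ and $q'$ to $q$, which proves the claim.

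Thus $E$ and the complete graph have the same connected components at every length threshold. Kruskal's algorithm on $E$ therefore returns an EMST.

Finally, given an arbitrary two-coloured input, compute an EMST of all its points. The tree path between the two points of a BCP has no edge longer than the BCP distance, and it contains a red–blue edge. So the shortest red–blue edge of the tree is a BCP. This proves Theorem 1. ∎

## 4. Dimension four

Hopcroft's problem asks whether any of $n$ points in the plane lies on any of $n$ lines. The best known time for it is $O(n^{4/3})$ [CZ]. Erickson's reductions [E1] (see also [GT]) show that BCP is at least as hard in dimension five and above. A variant of the usual squaring trick works in dimension four, with polynomial spread.

Consider points $(a,p)$ and lines $\{(a,p):ab+p+q=0\}$, where all $a,p,b,q$ are integers of absolute value at most an integer $U\ge2$.

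**Proposition 11.** This version of Hopcroft's problem reduces in linear time to BCP, and hence to EMST, in $\mathbb R^4$ with integer coordinates of size $U^{O(1)}$.

*Proof.* Let $t=1/(c_0U^3)$ for a large integer constant $c_0$. Map each point and each line, respectively, to
$$x=\big(2ta,\ -4t^3ap,\ 2t^2p,\ 2t^2a^2+2t^4(a^4-p^2)\big),$$
$$y=\big(-4t^3bq,\ 2tb,\ -4t^2q,\ 1-2t^2b^2-2t^4(b^4+2q^2)\big).$$
Up to errors $O(t^6U^6)$, the four squared coordinate differences are
$$4t^2a^2+16t^4abq,\qquad 4t^2b^2+16t^4abp,\qquad t^4(2p+4q)^2,$$
$$1-4t^2(a^2+b^2)+t^4(8a^2b^2+4p^2-8q^2).$$
Adding them gives
$$|x-y|^2=1+8t^4(ab+p+q)^2+O(t^6U^6).$$
For large $c_0$ the error is less than $t^4$. So an incidence exists if and only if some red–blue pair has squared distance below $1+4t^4$. Multiplying all coordinates by $t^{-4}$ makes them integers of size $U^{O(1)}$. ∎

Consequently, extending Theorem 1 to any dimension $d\ge4$ would solve these instances of Hopcroft's problem in time $n\log^{O(1)}U$.
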